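\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\GG}{\mathbb{G}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\PA}{PA}

\title[The Elementary Theory of Partially Commutative Groups]{Decidability of the Elementary Theory of Partially Commutative Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every finitely generated partially commutative group (right-angled Artin group) has a decidable elementary theory in the language with constants. This solves Tarski's decision problem for these groups.

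We interpret the group in non-standard models of arithmetic and show that the type of a subgroup closed under long overlaps of geodesics is determined by its algebraic structure. It follows that a finite extension of Peano arithmetic proves or refutes every first-order sentence about the group.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a finite graph. The partially commutative group $\GG=\GG(\Gamma)$ is generated by the vertices of $\Gamma$, subject to the relations that adjacent vertices commute.

Two fragments of the theory of $\GG$ are known to be decidable. Diekert and Muscholl \cite{DM} treated the existential theory. The positive theory was treated by Diekert and Lohrey \cite{DL} and by Casals-Ruiz and Kazachkov \cite{CK}, the latter as a first step towards the full elementary theory. For free groups the corresponding results are those of Makanin \cite{Mak} and Merzlyakov \cite{Merz}. They were followed by the solution of Tarski's problems by Kharlampovich and Myasnikov \cite{KM} and by Sela \cite{Sela6}, decidability being proved in \cite{KM}. Sela also analysed free products \cite{Sela10}.

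Much less is known beyond free and direct products. Casals-Ruiz, Kazachkov and de la Nuez Gonz\'alez \cite{CKN} found an invariant of the elementary theory of $\GG$, the core of $\Gamma$. Andr\'e and Fruchter \cite{AF} extended Merzlyakov's theorem to acylindrically hyperbolic groups. To our knowledge, even the $\forall\exists$-theory of the group defined by a pentagon has not been shown to be decidable in the literature. The difficulty is that $\GG$ is usually not relatively hyperbolic and may contain direct products of free groups.

\begin{thmA}
The elementary theory of every finitely generated partially commutative group, in the language with constants, is decidable. It remains decidable when predicates for the subgroups generated by subsets of $\Gamma$ are added.
\end{thmA}

The definition of $\GG$ by normal forms makes sense in any model $\cN$ of Peano arithmetic $\PA$, and gives a group $\GG(\cN)$. Non-standard free groups are studied in \cite{MN}. We deduce Theorem A from the following statement.

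\begin{thmB}
There is an extension $\PA_\Gamma$ of $\PA$ by finitely many true sentences with the following property. If $\cN$ and $\cN'$ are saturated models of $\PA_\Gamma$ of cardinality $\aleph_1$, then there is an isomorphism $\GG(\cN)\to\GG(\cN')$ which fixes $\GG$ and respects the subgroups defined by subsets of $\Gamma$.
\end{thmB}

The models $\cN$ and $\cN'$ need not be elementarily equivalent. The decision procedure is therefore a search for a proof in $\PA_\Gamma$. We obtain no bound on its complexity.

In Section \ref{sec:closed} we introduce closed subgroups of $\GG(\cN)$ and study equations over them. Section \ref{sec:ext} describes extensions of closed subgroups, and Section \ref{sec:gen} constructs generic solutions. The main step is Theorem \ref{thm:approx}. It deforms an arbitrary tuple, without creating long overlaps, into a limit of tuples built from a closed subgroup by adding free letters and enlarging centralisers. In Section \ref{sec:th} we use it in an induction on the number of quantifiers, followed by an induction on $\Gamma$.

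We do not use the solutions of Tarski's problems, but several ideas are borrowed from them and from related work. The generic solutions are versions of Merzlyakov's words and of Sela's test sequences. The shortening argument is that of Rips and Sela \cite{RS}. The cutting of triangles follows Dunwoody and Delzant \cite{Del}. The main external tool is the Rips theory of band complexes, recalled in Proposition \ref{prop:rips}.

\section{Preliminaries}

\subsection{Partially commutative groups}

Until Section \ref{sec:end} we assume that $\Gamma$ has at least two vertices and is not a join. Let $S$ be the union of the subgroups $\GG(\Lambda)$, where $\Lambda$ runs over the proper induced subgraphs of $\Gamma$. We work in the Cayley graph of $\GG$ with respect to $S$, with base vertex $o$. Put $|g|=d(o,go)$ and $\tr(g)=\min_p d(p,gp)$. The length of a tuple is the largest length of an entry.

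This graph is the top-level space of the hierarchically hyperbolic structure of \cite{BR}. So it is hyperbolic, and the action is acylindrical \cite[Theorem 14.3]{BHS}. An element which is not conjugate into $S$ is loxodromic. Indeed, high powers of a cyclically reduced word involving every letter contain a chain of successively non-commuting letters running through $\Gamma$ arbitrarily often. As $\GG$ is torsion-free, the following hold for some constant $k_0$.
\begin{enumerate}
\item[(G1)] The graph is $k_0$-hyperbolic. Every element is either conjugate into $S$ or loxodromic.
\item[(G2)] The centraliser $C(u)$ of a loxodromic element is infinite cyclic and malnormal. A generator $w$ is called a \emph{root}. It translates along a uniform quasi-geodesic, its \emph{axis}, and $\tr(w^n)\ge |n|/k_0-k_0$. Every vertex $p$ is within $d(p,up)+k_0$ of the axis.
\item[(G3)] Suppose that $u\ne1$ moves both ends of a geodesic of length greater than $k_0(\ell+1)$ by at most $\ell$. Then $u$ is loxodromic, and the geodesic follows its axis except within $k_0(\ell+1)$ of the ends.
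\item[(G4)] The axes of non-commuting roots $w,w'$ fellow-travel for at most $k_0(\tr w+\tr w'+1)$.
\end{enumerate}
We also use two algebraic facts.
\begin{enumerate}
\item[(G5)] If $g_1\cdots g_k=1$, then each $g_i$ is a geodesic product of elements $g_i^j=(g_j^i)^{-1}$, and the relation follows by interchanging such elements with disjoint commuting supports \cite[Section 3.2]{CK}.
\item[(G6)] The group $\GG$ has a faithful representation over $\BZ$ \cite{Hum}.
\end{enumerate}
Fix two non-commuting roots $a_1,a_2\in\GG$.

\subsection{Non-standard groups}

Let $\PA_\Gamma$ consist of $\PA$, the basic properties of normal forms, and the sentences (G1)--(G6) for all induced subgraphs of $\Gamma$ to which they apply. Decidability is an arithmetical statement, so we may assume the continuum hypothesis. Fix a saturated model $\cN$ of $\PA_\Gamma$ of cardinality $\aleph_1$ and put $M=\GG(\cN)$. \emph{Internal} means definable in $\cN$ with parameters. A countable internal set is finite.

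For $x,s\in\cN$ we write $x=O(s)$ if $x\le ks$ for some standard $k$, and $x\ll s$, or $x=o(s)$, if $kx\le s$ for every standard $k$. We write $x\asymp s$ if $x=O(s)$ and $s=O(x)$. The centraliser of a loxodromic element of $M$ is isomorphic to the additive group $\BZ^*$ of integers of $\cN$.

Let $M_\Lambda$ be the version of $\GG(\Lambda)$ in $\cN$. Let $M_0$ be the subgroup of elements of finite length. It is generated by the $M_\Lambda$ with $\Lambda$ proper.

\begin{lemma}\label{lem:local}
Every relation in $M_0$ between elements of these groups $M_\Lambda$ follows from relations holding inside the $M_\Lambda$.
\end{lemma}
\begin{proof}
Apply (G5). The union of two disjoint non-empty commuting supports is a join, hence a proper subgraph.
\end{proof}

A \emph{Diophantine formula} is an existentially quantified finite conjunction of equations and conditions $|x|\le k$, where $x$ is a quantified variable and $k$ is standard. A tuple $h'$ \emph{specialises} to $h$ over a set $E$ if every Diophantine formula over $E$ which holds for $h'$ holds for $h$. In this case a word that is non-trivial, or loxodromic, at $h$ is also so at $h'$.

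By a \emph{countable model} we mean a subgroup $\GG(\cN_0)$, where $\cN_0\prec\cN$ is countable. Formulas of arithmetic over it may have parameters in $\cN_0$. Every countable set lies in a countable model.

\subsection{Trees}

Let $s\in\cN$ be infinite. Divide the metric by $s$ and identify points at infinitesimal distance. The result is a disjoint union $\TT_s$ of real trees, on which $M$ acts. An element is \emph{short} if its length is $\ll s$.

For $|u|=O(s)$ we write $[u]$ for the segment $[o,uo]$ of $\TT_s$. If $u$ lies in a subgroup $D$, we call $[u]$ a \emph{$D$-segment}. An \emph{overlap} of $[u]$ and $[v]$ is an element $g\in M$ such that $[u]\cap g[v]$ contains an arc. Arcs are always non-degenerate.

The axis of a root $w$ with $\tr(w)\ll s$ gives lines in $\TT_s$, called \emph{periodic lines}. An arc is \emph{periodic} if it lies on such a line, and \emph{aperiodic} if it has no periodic subarc.

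\begin{lemma}\label{lem:tree}\
\begin{enumerate}
\item If $g\neq1$ fixes an arc, then $g$ is loxodromic and the arc lies on a periodic line of its root. Periodic lines that share an arc coincide and have the same root up to inversion. No element reverses an arc.
\item If non-trivial elements move both ends of an arc by arbitrarily small amounts, then the arc is not aperiodic. Hence an aperiodic arc lies in only finitely many translates $g[v]$ of a given segment.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) follows from (G2)--(G4). In (2), the elements with small enough displacement are loxodromic and their axes contain the middle of the arc. By (G4) they have a common root $w$, and $\tr(w)\ll s$. If infinitely many translates $g[v]$ contain the arc, then their positions accumulate, and the quotients $g'g^{-1}$ are elements of this kind.
\end{proof}

\section{Closed Subgroups and Equations}\label{sec:closed}

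\subsection{Closed subgroups}

\begin{defn}
A subgroup $\GG\le D\le M$ is \emph{closed} if the following hold.
\begin{enumerate}
\item[(C1)] Every true Diophantine sentence over $D$ has witnesses in $D$.
\item[(C2)] Every finite tuple in $D$ has a $D$-conjugate of length $O(\mu+1)$, where $\mu$ is the least length of an $M$-conjugate.
\item[(C3)] The group $D$ contains the roots of its loxodromic elements. At every scale, it contains the roots of periodic arcs of $D$-segments, and all overlaps of $D$-segments along aperiodic arcs.
\end{enumerate}
A subgroup is \emph{strong} if it contains $M_0$, contains all overlaps of its segments, and satisfies (C2) for single elements. It is \emph{full} if it contains $M_0$ and the centralisers of its loxodromic elements. The \emph{hull} of a set is the least full subgroup containing it.
\end{defn}

Countable models are closed, since the roots and the finite sets of overlaps in Lemma \ref{lem:tree} are definable. Every countable subset of a closed group lies in a countable closed subgroup. A full closed group is strong: an overlap along a periodic arc conjugates one root of $D$ to another, and so lies in $C(w)D$ for a root $w\in D$, by (C1).

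\begin{lemma}\label{lem:tiny}
Let $E$ be a countable model and $[u],[v]$ two $E$-segments. Let $g',g$ be short, with $g'$ specialising to $g$ over $E$. If $g'$ is an overlap of $[u]$ and $[v]$, then so is $g$.
\end{lemma}
\begin{proof}
If the common arc is aperiodic, then $g'\in E$ and $g=g'$. Otherwise it has a periodic subarc, and $g'w'g'^{-1}=w$ for the corresponding roots $w,w'\in E$. The same equation holds for $g$. So $g'g^{-1}$ is a short element of $C(w)$, and it fixes that subarc.
\end{proof}

\subsection{Triangular systems}

A \emph{system} $X$ over $D$ is a finite set of variables, together with finitely many relators
$$
z_1c_1z_2c_2z_3c_3\quad(\text{\emph{triangles}}),\qquad z_1c_1z_2c_2\quad(\text{\emph{bigons}}).
$$
Here the $z_i$ are variables or their inverses, and $c_i\in D$. Any finite system of equations takes this form after adding variables. Let $c(X)$ be the largest length of a coefficient. We order systems lexicographically by the number of triangles and the number of variables.

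Each variable has two ends. Each corner of a relator joins two ends and is labelled by its coefficient. The components of the resulting labelled graph are the \emph{nodes} of $X$. The labels of the loops at an end form the \emph{holonomy group} of its node.

Multiplying a variable at one end by an element of $D$ changes only the adjacent labels. We call this \emph{regauging}. A node is \emph{tight} if its labels have finite length, or if its holonomy fixes no point of $\TT_s$, where $s$ is the largest length of its labels. If $D$ satisfies (C2), any node can be made tight: make the labels of a spanning tree trivial, and conjugate the others. A system is tight if all its nodes are.

\subsection{Solutions much longer than the coefficients}

\begin{prop}\label{prop:rips}
Let $h$ be a solution of $X$ of infinite length $s\gg c(X)$. Let $\Pi$ be generated by $h$, the coefficients and the generators of $\GG$, and let $\delta>0$. There is a finite bipartite graph of groups $\Delta$, with vertices called \emph{joints} and \emph{pieces}, and an epimorphism $\pi_1\Delta\to\Pi$. There is also an equivariant map $\pi$ from the joints of the Bass--Serre tree to $\TT_s$, sending a base joint to $o$. They have the following properties.
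\begin{enumerate}
\item The generators of $\Pi$ lift to generators of $\pi_1\Delta$ satisfying the relators of $X$. The short ones lie in the group of the base joint.
\item If the path defined by a variable $z$ visits the joints $x_0,\dots,x_k$, then $\sum d(\pi x_{i-1},\pi x_i)$ exceeds the length of $[h(z)]$ by at most $\delta$.
\item Each piece of the Bass--Serre tree is of one of three types.

\emph{Free:} it has two neighbours, with distinct images, and its group has trivial image in $\Pi$.

\emph{Periodic:} its neighbours map into a periodic line. Its group has non-trivial image in $\Pi$, and induces a finitely generated group of translations of this line.

\emph{Surface:} the image of its group is the group of a compact hyperbolic surface $\Sigma$, acting on a subtree dual to an arational measured lamination $\lambda$. Its neighbours map bijectively onto finitely many orbits of \emph{marked points} of this subtree, which include the points fixed by boundary subgroups. The edge groups map onto the stabilisers of these points.
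\end{enumerate}
\end{prop}
\begin{proof}
This is the output of the Rips machine, and we recall how it arises. Form the band complex of the partial isometries that the generators induce on the union of the segments $[h(z)^{\pm1}]$. The relators and the short generators are represented by loops in leaves. Attach discs along the relators. The dual tree maps to $\TT_s$, isometrically on each $[h(z)]$. It is transversely covered by finitely many orbits of simplicial arcs and of indecomposable subtrees; see \cite[Theorem 3.1]{GLP} and \cite[Proposition 1.25]{Gui2}.

By Lemma \ref{lem:tree}, a simplicial arc is a free or a periodic piece. If the image of an indecomposable subtree contains a periodic arc, then it lies in one periodic line. For any other indecomposable subtree, the arc stabilisers have trivial image, and the axial case is excluded by Lemma \ref{lem:tree}(2). After attaching finitely many more discs along loops in leaves killed by $h$, such a component is of surface or of exotic type \cite{Gab,GLP,BF}.

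By narrowing a band, an exotic component unfolds into finitely many orbits of simplicial arcs, whose stabilisers fix arcs of the component. This can be done while keeping finitely many given loops in leaves, and changing the lengths of finitely many given paths arbitrarily little \cite[Section 7]{Gui1}. The new arcs are free pieces.

If a surface component does not embed in $\TT_s$, we fold two of its arcs having the same image. The folded subtree is again geometric and indecomposable, and we repeat the argument for it. If it is again of surface type, its group is a proper quotient of the previous one, by Skora's theorem \cite{Sk}. There is no infinite chain of proper epimorphisms between surface groups, so the process stops; compare \cite[Appendix A]{Gui2}.

Now take for $\Delta$ the quotient of the skeleton of the resulting transverse covering. The orbit of $o$ and the points fixed by boundary subgroups are included among the joints.
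\end{proof}

A \emph{passage} is a step from a joint through a piece to another joint. Its \emph{width} is the distance between the images of the two joints. A \emph{marking} is a homomorphism to $M$ from the path group of $\Delta$, which is generated by the vertex groups and the edges. We only use markings whose restrictions to the vertex groups factor through their images in $\Pi$. A marking assigns an element of $M$ to every passage. If it fixes the coefficients, then it defines a solution of $X$.

We shall change markings on the pieces and their edges, keeping them on the joints. Suppose that the group $A$ of a periodic piece maps into $C(\rho)$, where $\rho$ is a root. Let $\chi$ be a homomorphism to $\BZ^*$ from the group of translations induced by $A$, and choose $n_e\in\BZ^*$ for each adjacent edge $e$. The corresponding \emph{twist} multiplies $a\in A$ by $\rho^{\chi(a)}$ and $e$ by $\rho^{n_e}$. We always take these exponents divisible by every standard integer.

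A marking is \emph{reduced} if its values are short, each periodic piece maps into the centraliser of a short root, and each surface group embeds with all non-peripheral elements loxodromic.

\begin{lemma}\label{lem:shrink}
The solution $h$ is defined by a marking which becomes reduced after twisting the periodic pieces and changing the marking on the other pieces. Consequently, every solvable system $X$ has a solution of length $O(c(X)+1)$.
\end{lemma}
\begin{proof}
Conjugate at each joint $x$ by an element carrying $o$ to $\pi(x)$. Then the joint groups are short, and the base joint is unchanged. Set the passage through each free piece equal to $1$. Twist each periodic piece so as to undo its translations and the distances between its neighbours.

For a surface piece and $\eta>0$, some mapping class makes all generators of $\pi_1\Sigma$ move a given point by less than $\eta$ \cite[Section 5]{RS}. The fixed points of the new boundary generators are then close to this point. The other marked points have dense orbits. So the edges can be chosen short up to $O(\eta s)$ as well. Letting $\eta\to0$ and using saturation, we get a reduced marking.

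It defines a solution of length $\ll s$. So a shortest solution cannot have infinite length $\gg c(X)$.
\end{proof}

\subsection{Solutions comparable with the coefficients}

Let $V(X)$ be the solution set of $X$ in $M$. Let $V_D(h)$ be the set of tuples that satisfy all equations over $D$ satisfied by $h$.

\begin{lemma}\label{lem:cut}
Let $D$ be strong and satisfy {\rm (C2)}. Let $X$ be a tight system over $D$ with $s=c(X)$ infinite, and $h$ a solution of length $O(s)$. Then there is a smaller tight system $X_1$ over $D$, with a solution $h_1$, and there are formulas
\begin{equation}\label{eq:cut}
z=y_0z_1y_1\cdots z_ky_k
\end{equation}
with the $z_i$ variables of $X_1$ and $y_i\in D$. They carry $h_1$ to $h$ and $V(X_1)$ into $V(X)$. If $V(X)=V_D(h)$, they give an isomorphism $V(X_1)\cong V(X)$.

Suppose that $D$ is also full. Allow regauging by an element $t\in M$ at each new node whose labels are all trivial, so that the $y_i$ now involve these $t$. Then we can arrange the following.
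\begin{enumerate}
\item All coefficients of $X_1$ are short, \eqref{eq:cut} is a geodesic in $\TT_s$, and $|y_i|\asymp s$ for $0<i<k$.
\item A node of $X$ with short labels survives unchanged, and $y_0=1$, respectively $y_k=1$, at each of its ends. A short variable between such nodes is unchanged.
\end{enumerate}
\end{lemma}
\begin{proof}
Each relator gives a closed polygon in $\TT_s$. Its sides are translates of the segments $[h(z)]$ and $[c]$, and its image is a finite tree. The overlaps between sides of the same polygon form a finite system of isometries on the disjoint union of these segments.

Colour a point if its orbit meets the interior of a coefficient segment. By Imanishi's theorem \cite[Theorem 3.1]{GLP}, the coloured set is a finite union of intervals, up to finitely many points. A coloured point lies in $g[c]$, where $g$ is the word read along its orbit. Give it the colour $gD$. This is well defined and locally constant, since $D$ contains all overlaps of $D$-segments.

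Call a node \emph{long} if one of its labels is not short. At a long node, colour the initial point of $[h(z)]$ by $D$, or the terminal point by $h(z)D$. An end at any other node gets a colour of its own, together with the same coset, and is never merged with anything. Each $[h(z)]$ now carries a finite sequence of maximal monochromatic segments, of which only the first and last may be degenerate.

Choose representatives $1=g_0,g_1,\dots,g_k=h(z)$ of their cosets. Introduce a variable $z_i$ with value $g_{i-1}^{-1}g_i$ for each $i\geq 1$. If $k=0$, then $z$ becomes a constant.

In the tree of a polygon, call a connected monochromatic subtree a \emph{patch}. The two sides of a bigon run through the same sequence of patches, so they give bigons between the new variables. For a triangle, take a point in each corner patch and consider the tripod they span. There are two cases.

(a) Some patch occurs in the sequences of all three sides. These sequences then split into three legs issuing from that patch, and we get only bigons.

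(b) Otherwise the sequences have the form $L_iL_j^{-1}$ for three legs $L_1,L_2,L_3$. We get bigons along the legs and one triangle at the centre.

The coefficients of the new relators lie in $D$, and these relators imply the old ones. Following an orbit from a coloured point to a coefficient segment expresses each $g_i$ as a word in the old variables and $D$, and this expression is a consequence of the new relators. So $V(X_1)$ is mapped isomorphically onto an algebraic subset of $V(X)$ containing $h$. This gives the statement about $V_D(h)$.

We show that $X_1$ is smaller. If case (a) occurs, there are fewer triangles. Suppose that it does not occur. At each end of a non-constant variable, call the point where its segment leaves the first patch the \emph{foot}. In case (b), and in a bigon with non-constant variables, the two feet at a corner coincide. If no variable at a long node were constant, its holonomy would therefore fix a point, contrary to tightness.

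So every long node carries a constant variable. Such a variable lies in no triangle, and shares bigons only with constant variables. Hence all variables at a long node are constant. Thus $X_1$ is obtained by deleting the components of $X$ that contain long nodes, and it has fewer variables.

The nodes with short labels survive unchanged. At every other new node, the corner labels carry feet to feet. So its holonomy $P$ fixes a foot $q$. Regauge to make the node tight.

Suppose that $D$ is full and $P\ne1$. By (C2), tightness is achieved at a point $xo$, $x\in D$, which $P$ also fixes in $\TT_s$. If $xo\neq q$, then $P$ centralises a root whose axis passes through both points. Multiplying $x$ by a power of that root, we get $xo=q$. If $P=1$, make all labels trivial and regauge by any $t\in M$ with $to=q$. All feet are now at $o$, which gives (1) and (2).
\end{proof}

\begin{prop}\label{prop:strong}
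Every strong subgroup $D$ is closed.
\end{prop}
\begin{proof}
An element fixing an arc of a $D$-segment is an overlap, so it lies in $D$. Let $u\in D$ be loxodromic, conjugated so that $|u|=O(\tr u+1)$. Then its root lies in $M_0$, or is an overlap of $[u^2]$ with itself. This gives (C3).

For (C2), take a tuple with $u\neq 1$ as an entry, and conjugate so that $|u|=O(\tr u+1)$. Let $p$ be a point that the tuple moves by $\mu$. We may assume that $s=d(o,p)\gg\mu+1$. Then $[o,p]$ lies on a periodic line of the root $w$ of $u$. If the tuple lies in $C(w)$, then its length is already $O(\mu+1)$. Otherwise $[o,p]\subset[v]$ for some entry $v$. The powers of $w$ of length at most $s/2$ are then overlaps, so all powers of length $O(s)$ lie in $D$. One of them moves $o$ to within $O(\mu+1)$ of $p$.

For (C1), replace the variables of bounded length by their values in $M_0$. It remains to solve a tight solvable system $X$ in $D$. Take the solution given by Lemma \ref{lem:shrink}. If $c(X)$ is finite, it lies in $M_0$. Otherwise apply Lemma \ref{lem:cut} and induction.
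\end{proof}

\section{Extensions of Closed Subgroups}\label{sec:ext}

\subsection{Enlarging centralisers}

Let $D$ be closed. Consider the groups $Z=M_0$ and $Z=C(w)$, where $w$ runs over the roots in $D$ up to inversion and $D$-conjugacy. By (C1) these roots are distinct up to inversion and $M$-conjugacy as well. Let $D^+$ be generated by $D$ and all these groups.

\begin{lemma}\label{lem:plus}
The group $D^+$ is the amalgam of $D$ with the groups $Z$ along the subgroups $D\cap Z$, and it is strong. Every $D^+$-segment is a finite concatenation of periodic arcs and of arcs contained in translates of $D$-segments at the same scale.
\end{lemma}
\begin{proof}
We first note the following.

$(*)$ \emph{Let $z\in Z$, and let $p\in D$ be loxodromic, with $p\notin Z$ if $Z=C(w)$. If $zpz^{-1}\in D$, then $z\in D$.}

Indeed, by (C1) some $z'\in D\cap Z$ conjugates $p$ in the same way. The group $C(p)\cap Z$ is trivial or consists of standard powers of the root of $p$, so it lies in $D$.

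Let $\cS$ be the bipartite graph on the cosets of $D$ and of the groups $Z$ in $D^+$, in which intersecting cosets are adjacent. Call the cosets of the groups $Z$ \emph{stations}. A station $gM_0$ is represented by the point $go$, and a station $gC(w)$ by the axis of $gwg^{-1}$.

Consider a path $\dots,D_{i-1},Y_i,D_i,Y_{i+1},\dots$ in $\cS$ without backtracking. We assume that it is closed, is periodic under an element of $D^+$, or joins two point stations. For each $D_i$, form the tuple consisting of the root, or the conjugates of $a_1,a_2$, attached to $Y_i$ and to $Y_{i+1}$. By (C2) there is a point $p_i\in D_io$ whose displacement $s_i$ under this tuple is of the least possible order. Let $s$ be the maximum of the numbers $s_i$ and $d(p_{i-1},p_i)$.

We claim that $s$ is infinite, and that $\tr(w)\ll s$ for the root $w$ of each station $Y_i$ which is an axis. Translate so that $D_{i-1}=D$ and $D_i=zD$, with $z\in C(w)\setminus D$. Write $p_{i-1}=xo$ and $p_i=zx'o$, where $x,x'\in D$.

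If $s$ is finite, then $x^{-1}zx'\in M_0$. By (C1) the same holds for some $z'\in D\cap C(w)$. Then $z'^{-1}z$ is a standard power of $w$, which is absurd. So all stations would be points, and consecutive ones would coincide. Thus $s$ is infinite.

If $\tr(w)\asymp s$, then the segments $[p_{i-1},w^kp_{i-1}]$ and $[w^{-k}p_i,w^kp_i]$ share an arc for a large standard $k$. If that arc is aperiodic, (C3) gives $z\in D$. Otherwise $(*)$, applied to the root of a periodic subarc, gives $z\in D$. This proves the claim.

So in $\TT_s$ the stations are points and periodic lines. Join $Y_i$ to $Y_{i+1}$ by their bridge, and consecutive bridges by a segment of the station between them. The $i$-th bridge is covered by finitely many $D_i$-translates of $D$-segments. Not all of these segments are degenerate: otherwise all stations pass through one point, which equals every $p_i$, contrary to the choice of $s$.

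Suppose that two of the segments share an arc. If both lie on stations, then these stations coincide. If one is a bridge in $D_i$ and the other lies on a station $Y$, then $Y$ is adjacent to $D_i$ by (C3), and $Y\neq Y_i,Y_{i+1}$. If both are bridges, in $D_i$ and $D_j$, then by (C3) either $D_i=D_j$, or both cosets are adjacent to an axis station other than $Y_i,Y_{i+1}$. In the last case $(*)$ shows that $D_i$ and $D_j$ are not consecutive.

None of this can happen for a shortest cycle in $\cS$. But a non-constant closed path in a tree has overlapping segments. Hence $\cS$ is a tree, which is the statement about the amalgam. Moreover, each of our paths now gives a geodesic in $\TT_s$.

This proves the last assertion. It also gives (C2) for elements hyperbolic in $\cS$; for elliptic elements (C2) is clear. Finally, an overlap of $D^+$-segments carries an arc of a bridge or station to another such arc. By the preceding analysis it lies in $D^+$.
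\end{proof}

By Proposition \ref{prop:strong}, the construction can be iterated. Thus the hull of a closed group is full and closed. We call the hull of a countable closed group \emph{small}. Every countable set, together with any small group, lies in a small group.

\subsection{Blocks}

A \emph{block} at scale $s$ is a subtree $Y\subset\TT_s$ with a group $H\le M$ preserving it and finitely many orbits of marked points $x_eo$. Either $H=1$ and $Y=[m]$ with its ends marked, or $H$ and $Y$ are as in a surface piece. We require that $gY\cap Y$ contain an arc only if $g\in H$. In particular, the arcs of $Y$ are aperiodic. In the first case $m$ is called a \emph{letter}. We normalise one of the $x_e$ to be $1$.

A block is \emph{generic} over a group $C$ if no translate of $Y$ shares an arc with a $C$-segment, and $x_e^{-1}H_ex_e\le C$ for the stabiliser $H_e$ of each marked point $x_eo$.

\begin{lemma}\label{lem:block}
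Let $C$ be strong and let the block be generic over $C$. Then $\langle C,H,x_e\rangle$ is the fundamental group of the graph of groups with vertex groups $C,H$ and edge groups $H_e$, and it is strong. Its segments are concatenations of translates of $C$-segments and of segments of $Y$. In particular, $\langle C,m\rangle=C*\langle m\rangle$ for a generic letter $m$.
\end{lemma}
\begin{proof}
Form the graph whose vertices are the cosets of $C$ and the translates of $Y$, with an edge for each marked point. A path gives a concatenation of $C$-segments and of segments of length $\asymp s$ in translates of $Y$. Consider it at the scale of its longest segment. Two segments sharing an arc belong to the same vertex. So there are no cycles, and paths without backtracking give geodesics. We conclude as in Lemma \ref{lem:plus}.
\end{proof}

By Lemma \ref{lem:plus}, a block which shares no arc with translates of segments of a countable closed group shares none with translates of segments of its hull. So genericity over a small group involves only countably many segments.

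\subsection{Isomorphisms}

Let $M'$ come from a second saturated model. A \emph{local isomorphism} is an isomorphism $f_0\colon M_0\to M'_0$ which fixes $\GG$ and maps each $M_\Lambda$ onto $M'_\Lambda$, for $\Lambda$ proper.

\begin{cor}\label{cor:iso}
Let $D\le M$ and $D'\le M'$ be closed, and suppose that each centraliser in them of a loxodromic element is countable or is the whole centraliser. Let $f\colon D\to D'$ be an isomorphism which maps $D\cap M_0$ onto $D'\cap M'_0$ and agrees there with a local isomorphism $f_0$. Then $f$ and $f_0$ extend to an isomorphism of the hulls.
\end{cor}
\begin{proof}
By (G1) and (C1), $f$ preserves loxodromic elements, and $D\cap C(w)$ is pure in $C(w)\cong\BZ^*$. An isomorphism between countable pure subgroups of saturated models of the theory of $\BZ$ is elementary, and so extends to these models. Hence $f$ extends to the amalgam $D^+$. In that amalgam, the centraliser of a loxodromic element is cyclic or is the whole centraliser. So we can iterate.
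\end{proof}

The hypothesis on centralisers holds for countable closed groups, and for free products of a small group with generic letters.

\section{Generic Solutions}\label{sec:gen}

In this section and the next, $B$ is a fixed small group.

\subsection{Letters}

\begin{lemma}\label{lem:letters}
For every infinite $\ell$ there is an infinite internal family $\fm$ of letters of length $(1+o(1))\ell$, such that all but countably many of them are generic over any given small group.
\end{lemma}
\begin{proof}
For a standard $K$, put $m_i=\prod_{j=1}^Ka_1a_2^{n_{ij}}$ for $i\le K$. Choose the exponents so that the powers of $a_2$ give arcs of pairwise different lengths in $\TT_\ell$, all very close to $1/K$. Consecutive arcs lie on different periodic lines.

An overlap of length $5/K$ matches two consecutive arcs of some $[m_i]$ with arcs of the same lengths, that is, with themselves. It fixes an arc meeting two periodic lines in arcs, so it is trivial. By overspill there is an infinite $K$ and a family of $K$ elements with the same bounds. Its members have no overlaps with each other, and only the trivial overlap with themselves.

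For each $\varepsilon>0$, a given segment therefore overlaps only finitely many members along arcs of length $\varepsilon$.
\end{proof}

\begin{defn}
A tuple is \emph{good} if it lies in the hull of $\langle B,t_1m_1,\dots,t_km_k\rangle$. Here $t_j\in M$ is arbitrary, and $m_j$ is a generic letter over some small group containing $B$, $t_j$ and the $t_im_i$ with $i<j$.

A tuple is \emph{approachable} over a countable model $E$ if it satisfies every formula of arithmetic over $E$ that holds for all good tuples of its size.
\end{defn}

Approachability is expressed by countably many formulas. So it passes to limits obtained by saturation.

\begin{lemma}\label{lem:appr}
A tuple $h$ which is approachable over $E$ remains so when we append any of the following:
\begin{enumerate}
\item a word in $h$ and $B\cap E$;
\item an element of the centraliser of a loxodromic entry;
\item $tm$, for any $t\in M$ and a suitable member $m$ of a family $\fm$ defined over $E$. We can choose $m$ generic over any given small group.
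\end{enumerate}
\end{lemma}
\begin{proof}
Let $\psi(h,x)$ hold for all good tuples. In (1), substitute the word for $x$. In (2), the formula saying that $\psi(h,x)$ holds for all $x$ in that centraliser, provided the entry is loxodromic, is true for all good $h$.

In (3), for good $h$ and any $t$, the set of $m\in\fm$ for which $\psi(h,tm)$ fails is internal and countable, hence finite. So the formula ``for every $t$, $\psi(h,tm)$ holds for more than half of the $m\in\fm$'' holds for all good $h$, and thus for ours. Now use saturation.
\end{proof}

\subsection{Surfaces}

\begin{lemma}\label{lem:surf}
Let $r$ be a reduced marking, $C$ a countable model containing it, and $\kappa>0$. We can change $r$ on a given surface piece so that this piece becomes a block, with passages of length $\kappa$ times their width, which shares no arc with a translate of a $C$-segment. If $r$ is approachable over $E\le C$, then so is the new marking.
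\end{lemma}
\begin{proof}
Represent the marked points by points of $\Sigma$, and the passages by geodesic arcs. Approximate $\kappa\lambda$ by a two-sided simple closed geodesic $c$ with a weight $\mu$. This is possible because $\lambda$ has no closed leaves; for non-orientable surfaces see \cite{EGPS}. The weights tend to $0$ as the approximation improves.

As $\Sigma$ carries an arational lamination, $c$ is a non-separating curve in a one-holed torus or the waist of a four-holed sphere. So there is an essential two-sided curve $d$ which $c$ crosses once, or twice in opposite directions.

Let $r_1$ be obtained from $r$ by the $n_1$-th power of the Dehn twist along $d$. Choose $n_1$ so that $s_1=\tr(r(d)^{n_1})$ is infinite and $|r|\ll s_1\ll s$, where $|r|$ is the length of $r$ on generators. Consecutive crossings with $d$ give arcs on different periodic lines. So at scale $s_1$ the surface group acts on the tree dual to $d$. In particular $r_1$ is injective on it, and $\rho=r_1(c)$ has translation length $\asymp s_1$.

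The element $\rho$ is a root. Indeed, a period of its axis consists of one periodic arc, or of two arcs read as $r(d)^{n_1}$ and $r(d)^{-n_1}$, and no loxodromic element is conjugate to its inverse. We also choose $n_1$ so that $\tr(\rho)$ is not the translation length of an element of $C$.

Let $r_2$ be obtained from $r_1$ by the $n_2$-th power of the twist along $c$, where $\tr(\rho^{n_2})=\mu s+o(s)$. In $\TT_s$ we get the tree dual to $\mu c$, whose edges lie on translates of the line of $\rho$. By the choice of $\tr(\rho)$, no edge shares an arc with a translate of a $C$-segment.

Let $g$ be an overlap of two passages along an arc of length at least $5\mu$. It matches two consecutive edges with two consecutive edges. So it agrees with some $r_2(\gamma)$, $\gamma\in\pi_1\Sigma$, up to a factor $\rho^j$. The second line leaves the first within $O(s_1)$ of the end of the edge, so $\rho^j$ translates by $O(s_1)$. Hence $j$ is standard, and $g\in r_2(\pi_1\Sigma)$.

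Fix two passages, with lifts $\alpha,\beta$ to the universal cover, and fix $\varepsilon>0$. We claim that the elements $\gamma$ giving overlaps of length $\varepsilon$ lie in a finite set independent of $c$, once $\mu c$ is close enough to $\kappa\lambda$. Otherwise we get translates $\gamma_k\beta$ converging to a point at infinity, such that the lifts of $\mu_kc_k$ crossing both $\alpha$ and $\gamma_k\beta$ have total weight at least $\varepsilon$. In the limit, the leaves of $\lambda$ ending at that point have positive measure. This is impossible, since $\lambda$ has no atoms.

Now let $\mu c\to\kappa\lambda$ and use saturation. Each $r_2$ is approachable when $r$ is, by Lemma \ref{lem:appr}.
\end{proof}

\subsection{Inflating a marking}

\begin{prop}\label{prop:inflate}
Let $r$ be a reduced marking, $C$ a countable model containing it, and $\kappa>0$. Fix an orientation of the line of each periodic piece, and a root $\rho$ for that piece. There is a marking $r^\sharp$, equal to $r$ on the joints, with the following properties.
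\begin{enumerate}
\item Every passage has length $\kappa$ times its width in $\TT_s$. In a periodic piece it runs along the line of $\rho$, in the positive direction exactly when the original passage does.
\item The other pieces are blocks. Their translates share no arcs with $C$-segments or with blocks from different pieces.
\item Let $r^\flat$ be any marking with values in $C$, obtained from $r$ by twisting the periodic pieces and changing it on the other pieces. Then $r^\sharp$ specialises to $r^\flat$ over $C$.
\item If $r$ is approachable over $E\le C$, and $E$ contains the families of letters of the required lengths, then $r^\sharp$ is approachable over $E$.
\end{enumerate}
\end{prop}
\begin{proof}
Twist the periodic pieces to obtain (1). The basic exponents, namely the $n_e$ and the values of $\chi$ on a basis, are prescribed only up to an infinite error. So we can take them linearly independent over $\mathbb{Q}$ modulo the exponents occurring in $C$. The twisted marking lies in $C^+$.

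Next treat the other pieces one at a time, by Lemmas \ref{lem:letters} and \ref{lem:surf}. Each time, work over a countable model containing everything constructed so far. This gives (1), (2) and, by Lemma \ref{lem:appr}, (4).

By Lemma \ref{lem:block}, the group $\widetilde C$ generated by $C^+$ and the blocks is strong. It retracts to $C^+$ by sending the blocks to their markings under $r^\flat$. In each $C(w)$ the new exponents span a divisible subgroup which meets $C$ trivially. So by Lemma \ref{lem:plus} there is an endomorphism of $C^+$, fixing $C$ and $M_0$, that sends the new exponents to those of $r^\flat$.

A Diophantine formula over $C$ which holds for $r^\sharp$ has witnesses in $\widetilde C$, by Proposition \ref{prop:strong}. Applying the composite homomorphism gives (3).
\end{proof}

In the same way, a letter which is generic over a small group specialises to $1$ over that group.

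\begin{cor}\label{cor:linear}
Let $h$ be a solution of $X$, and let $\theta$ be a finite conjunction of negated Diophantine formulas true for $h$. Let $\ell$ bound $c(X)$ and the lengths of some chosen entries of $h$. Then $X$ has a solution of length $O(\ell+1)$ which satisfies $\theta$ and has the same chosen entries.
\end{cor}
\begin{proof}
Take a shortest solution with the last two properties, and suppose that its length is $s\gg\ell+1$. Apply Proposition \ref{prop:rips} with $\delta=1/2$, and reduce the marking by Lemma \ref{lem:shrink}. Inflate it with $\kappa=1/2$ over a model containing the solution, its marking and the parameters of $\theta$.

The new solution has length at most $3s/4+o(s)$ and has the same chosen entries. It specialises to the old one, so it satisfies $\theta$. This is a contradiction.
\end{proof}

\section{Approximation of Tuples}

Let $h$ be a finite tuple in a countable model $E$. Let $R$ be a set of entries of infinite length, which we call \emph{recorded}. We write $V(h)$ for $V_B(h)$. By (G6), $M$ is linear over a domain, so it is equationally Noetherian \cite{BMR}. We assume that $E$ contains the coefficients of a finite system defining $V(h)$.

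\begin{defn}\label{def:close}
A tuple $h'$ is \emph{close} to $h$, with respect to $R$ and $E$, if the following hold.
\begin{enumerate}
\item[(A1)] $h'\in V(h)$, and $h'$ specialises to $h$ over $E$.
\item[(A2)] $|h'(z)|=(1+o(1))|h(z)|$ for $z\in R$. We identify $[h'(z)]$ with $[h(z)]$ at this scale.
\item[(A3)] For $z\in R$, if an $E$-segment shares no arc with $[h(z)^{\pm1}]$, then it shares none with $[h'(z)^{\pm1}]$.
\item[(A4)] Let $I$ and $J$ be arcs at the same scale, each in a recorded segment or an $E$-segment, with $I$ aperiodic for $h$. If $g$ carries $J$ onto $I$ for $h'$, then some $\bar g$ carries $J$ onto $I$ in the same way for $h$. The assignments $h'\mapsto h$ and $g\mapsto\bar g$ extend to a homomorphism fixing $E$.
\end{enumerate}
\end{defn}

By Lemma \ref{lem:tree}, for given $I$ there are finitely many possible $\bar g$. They lie in $E$ and are determined by their positions. So closeness is expressed by countably many formulas over $E$. For (A4), these say that an approximate overlap along $I$ is near the position of one of the elements $\bar g$ for a slightly smaller arc, and that approximate overlaps at given positions satisfy no relation that fails for the $\bar g$. In particular, closeness passes to limits.

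\begin{theorem}\label{thm:approx}
For every finite tuple $h$ and every such $E$, there is a tuple $h'$ which is approachable over $E$ and close to $h$, with all entries of infinite length recorded.
\end{theorem}
\begin{proof}
The statement becomes stronger when $E$ grows, so we add to $E$ any countable data that depend only on $h$. Algebraic sets over $B$ have an ordinal rank with respect to inclusion, and this rank is invariant under isomorphisms. We use induction on the rank of $V(h)$.

Call $(X,h,R)$ \emph{admissible} if $X$ is a tight system over $B$ with $V(X)=V(h)$, and the labels at the two nodes of each recorded variable are $\ll$ its length.

We can reach this situation by adding variables. Take equations defining $V(h)$ and a new variable $e$, subject to $[e,a_1]=[e,a_2]=1$, which forces $e=1$. Replace each coefficient $b$ by a variable $z_b$ with the relator $z_b^{-1}ebe^{-1}$, and triangulate. The terminal end of $e$ is a node by itself. It is tight, because $a_1$ and $a_2$ fix only $o$. All other labels have finite length.

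For an admissible triple put $s=\max(|h|,c(X))$. We prove that there is an approachable $h'$, close to $h$, such that
\begin{equation}\label{eq:upper}
|h'(z)|\le|h(z)|+o(s)\quad\text{for every variable } z .
\end{equation}
If $s$ is finite, take $h'=h$, which lies in $M_0\le B$. If $V(h)$ has rank smaller than the one under consideration, the assertion follows from the theorem for that rank; entries of finite length are then fixed by (A1). Otherwise we use induction on the size of $X$, and then on the number of recorded variables.

\medskip\noindent\emph{Case 1: $c(X)\asymp s$.}
Apply Lemma \ref{lem:cut} with $D=B$. By admissibility, both ends of a recorded variable lie at nodes with short labels. In $X_1$ we record the short recorded variables of $X$, which are unchanged. We also record the variables $z_i$ of length $\asymp s$ occurring in the formulas \eqref{eq:cut} for recorded $z$.

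Either the resulting triple is admissible, or $V(h_1)$ has smaller rank. In both cases induction gives $h_1'$.

At each node where an element $t\in M$ was used, replace $t$ by $tm$. Here $m$ is a letter of length about $\sqrt s$, chosen by Lemma \ref{lem:appr}(3) and generic over everything so far. Then \eqref{eq:cut} gives an approachable solution $h'$ of $X$. Sending the letters to $1$ and $h_1'$ to $h_1$, we get (A1). The bound \eqref{eq:upper} is clear.

Let $z$ be recorded and of length $\asymp s$. The path of $h'(z)$ consists of translates of the segments $[h_1'(z_i)]$ and of the $E$-segments $[y_i]$, separated by short elements. By Lemma \ref{lem:tiny}, the letters create no backtracking. There is none between $y_i$ and a neighbouring recorded variable, by (A3) for $h_1'$. There is none between $y_{i-1}$ and $y_i$ across a short $z_i$, by Lemma \ref{lem:tiny} again. So the path is a geodesic, and (A2) holds. The same argument at its two ends gives (A3).

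For (A4), extend the homomorphism given for $h_1'$ to a homomorphism $\psi$ killing the letters. Divide an overlap $g$ into finitely many subarcs, each lying in a single segment of both paths. On each subarc, $g=pg_ip'^{-1}$, where $p,p'$ are prefixes of the two paths and $g_i$ is an overlap to which (A4) for $h_1'$ applies. So $\psi(g)$ is defined, and it realises each of these subarcs for $h$. Hence we can take $\bar g=\psi(g)$.

\medskip\noindent\emph{Case 2: $c(X)\ll s$.}
Let $R_0$ be the set of short recorded variables. We first construct a short approachable tuple $r$ which is close to $h$ with respect to $R_0$.

Let $\theta$ be a finite conjunction of negated Diophantine formulas over $E$, true for $h$. Corollary \ref{cor:linear} gives a solution $r_\theta$ satisfying $\theta$ and equal to $h$ on $R_0$. Its length is $O(\ell+1)$, where $\ell$ is the maximum of $c(X)$ and the lengths in $R_0$.

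Our assertion is available for $(X,r_\theta,R_0)$. If $V(r_\theta)\ne V(h)$, the rank has dropped. If $R_0\ne R$, fewer variables are recorded. If $R_0=R$, then $r_\theta$ falls under the finite case, under Case 1, or under Case 2 with a recorded variable which is not short; we treat those situations first.

So there is a short approachable $r'_\theta$ close to $r_\theta$, and it satisfies $\theta$. Take for $r$ a short limit of these tuples as $\theta$ grows. Then $r$ specialises to $h$. The elements $\bar g$ for $R_0$ lie in $E$ and do not depend on $\theta$, so (A4) holds for $r$ with respect to $h$. If $R_0=R$, put $h'=r$.

Otherwise apply Proposition \ref{prop:rips} to $h$, with a small $\delta$. By (A1), $r$ induces an embedding of $\Pi$ that keeps loxodromic elements loxodromic. So it defines a reduced marking.

We orient the roots $\rho$ of the periodic pieces compatibly with their lines for $h$, making one choice for each $\Pi$-orbit of lines. We impose one condition. If $r(\gamma)\rho\, r(\gamma)^{-1}=w\in E$ for some $\gamma\in\Pi$, then $h(\gamma)$ carries the line of the piece to the line of $w$, and we require this map to preserve orientation. This is consistent: if $r(\gamma)$ conjugates one element of $E$ to another, then so does $h(\gamma)$.

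Inflate with $\kappa=1$, over a model containing $E$ and $r$. We get an approachable solution $h^\sharp$, equal to $r$ on $R_0$, which specialises to $r$. So (A1) holds, and $h^\sharp$ also embeds $\Pi$. Conditions (A2)--(A4) for $R_0$ are inherited from $r$. It remains to check them at scale $s$, up to an error $O(\delta)$.

An element $\gamma\in\Pi$ defines broken paths for $h^\sharp$ and for $h$, with corresponding segments of equal length. Suppose that two consecutive non-degenerate segments overlap for $h^\sharp$. Then they lie in the same translate of a block, or on the same periodic line. This is expressed by a relation in $\Pi$: the element between them lies in an edge group, or conjugates one periodic group into the centraliser of the other. So the same holds for $h$. By the choice of orientations, the two segments have the same relative position for $h$, and we can merge them in both paths.

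Repeating this, we obtain a piecewise isometry $\pi_\gamma$ from $[h^\sharp(\gamma)]$ onto a path from $o$ to $h(\gamma)o$. Hence the map $h^\sharp(\gamma)o\mapsto h(\gamma)o$ does not increase distances in $\TT_s$. For a variable $z$, Proposition \ref{prop:rips}(2) shows that the two lengths differ by at most $\delta$. This gives (A2) and \eqref{eq:upper} up to $\delta$.

For (A3), consider a common initial segment of $[h^\sharp(z)]$ and an $E$-segment. It contains no arc of a block, so it consists of periodic arcs whose roots lie in $E$. By specialisation and the condition on orientations, $\pi_z$ maps each of their lines to itself, preserving orientation. As $\pi_z$ fixes $o$, it fixes the whole segment. So all but $\delta$ of that segment lies in $[h(z)]$. The same applies to $z^{-1}$.

For (A4), let $I$ be aperiodic for $h$, and let $\delta$ be small compared with its length. If $I$ lies in an $E$-segment, then no translate of $[h^\sharp(z)]$ contains it, since $[h^\sharp(z)]$ consists of periodic arcs and arcs of blocks.

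If $I$ lies in a recorded segment, then for $h^\sharp$ it contains an arc of a block. Otherwise $\pi_z$ would cover the middle of $I$ by periodic arcs. An overlap $g$ along $I$ must therefore match two translates of the same block. So $g=h^\sharp(\gamma)$ for some $\gamma\in\Pi$.

The map between the orbits does not increase distances, and it preserves the lengths of both segments up to $\delta$. Hence $h(\gamma)$ realises the same overlap up to $O(\delta)$. Put $\bar g=h(\gamma)$. The homomorphism required in (A4) comes from the specialisation of $h^\sharp$ to $r$, followed by the homomorphism for $r$.

Thus any finite set of the required formulas holds for $h^\sharp$ when $\delta$ is small enough. Saturation gives $h'$.
\end{proof}

\begin{cor}\label{cor:copy}
Let $E$ be a countable model. There is an embedding $j\colon E\to M$ such that $j$ fixes $E\cap B$, the group $j(E)$ is closed, $j(E)\cap M_0=E\cap M_0$, and every finite tuple in $j(E)$ is approachable over $E$.
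\end{cor}
\begin{proof}
Apply Theorem \ref{thm:approx} to an exhaustion of $E$ by finite tuples, and take a limit. By (A1), the resulting map $j$ is an injective homomorphism fixing $E\cap B$, and $j(E)$ specialises to $E$. By (A2), it preserves infinite lengths up to a factor $1+o(1)$. This gives the statement about $M_0$.

A true Diophantine sentence over $j(E)$ specialises to one over $E$. Its witnesses in $E$ are carried by $j$ to witnesses for the original sentence. This proves (C1).

Let $P\le E$ be generated by finitely many elements of length $O(s)$. Then $P$ and $j(P)$ have the same length function in $\TT_s$. So the convex hulls of their orbits are equivariantly isometric. This gives (C2). It also shows that an arc of $[u]$ on the periodic line of $w\in E$ corresponds to an arc of $[j(u)]$ fixed by $j(w)$.

By (A4), an aperiodic arc of $[u]$ corresponds to an aperiodic arc of $[j(u)]$, since a periodic arc has overlaps in infinitely many positions. If $g$ is an overlap along such an arc, then $g$ and $j(\bar g)$ agree on it. So $g=j(\bar g)$.

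It remains to show that $j$ takes roots to roots. Let $w\in E$ be a root with $|w|=O(\tr w+1)$. We may assume that $|w|$ is infinite. By specialisation, $j(w)$ is not a proper standard power. If it were an infinite power, then its axis would be periodic at scale $|w|$. So $j(w)$ would commute with $j(w')$ for some root $w'\in E$ with $\tr(w')\ll\tr(w)$. Then $w$ would commute with $w'$, which is impossible. This completes the proof of (C3).
\end{proof}

\section{The Elementary Theory}\label{sec:th}

We use the language of groups with predicates for the subgroups $M_\Lambda$, for $\Lambda$ proper.

\subsection{Isomorphisms between small groups are elementary}

\begin{theorem}\label{thm:elem}
Let $B\le M$ and $B'\le M'$ be small, and let $f\colon B\to B'$ be an isomorphism extending a local isomorphism. Then $M\models\phi(b)$ if and only if $M'\models\phi(f(b))$, for every formula $\phi$ and every tuple $b$ in $B$.
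\end{theorem}
\begin{proof}
We use induction on the quantifier rank, simultaneously for all $M,M',B,B'$ and $f$. The case of rank $0$ is clear. Let $\phi$ have rank $n$, and suppose that $M\models\phi(b,y)$. By symmetry, it suffices to find $y'$ with $M'\models\phi(f(b),y')$.

Take a countable model $E$ containing $b$ and $y$, and let $j$ be as in Corollary \ref{cor:copy}. By Corollary \ref{cor:iso}, $j$ extends to an isomorphism between the hulls of $E$ and $j(E)$ which is the identity on $M_0$. By induction, $M\models\phi(b,j(y))$. As $j(y)$ is approachable over $E$, some good element satisfies $\phi(b,\cdot)$.

So we may assume that $y$ lies in the hull of $\langle B,t_1m_1,\dots,t_km_k\rangle$, with $m_i$ generic over a small group $C_i$ as in the definition. Choose letters $n_1,\dots,n_k$ with $|n_1|\ll\dots\ll|n_k|$, infinitely longer than the $m_i$ and than all elements of countable closed groups whose hulls are $B$ and the $C_i$.

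For $i=k,k-1,\dots,1$ in turn, consider the isomorphism
$$
C_i*\langle m_i\rangle*\langle n_{i+1},\dots,n_k\rangle\longrightarrow C_i*\langle n_i\rangle*\langle n_{i+1},\dots,n_k\rangle
$$
which sends $t_im_i$ to $n_i$, and fixes $C_i$ and the other letters. Both groups are closed by Lemma \ref{lem:block} and Proposition \ref{prop:strong}. The isomorphism extends to their hulls, and by induction it preserves $\phi$. So we may assume that $y$ lies in the hull of $B*\langle n_1,\dots,n_k\rangle$.

Choose successive generic letters $n_1',\dots,n_k'$ over $B'$ in $M'$. Extend $f$ by $n_i\mapsto n_i'$, and then to the hulls. By induction once more, $M'\models\phi(f(b),f(y))$.
\end{proof}

\begin{cor}\label{cor:lift}
Every local isomorphism $f_0$ extends to an isomorphism $M\to M'$.
\end{cor}
\begin{proof}
The argument is the usual one for stably embedded sets; compare \cite[Appendix]{CH}. The group $M_0$ is strong and its hull is small. By Corollary \ref{cor:iso} and Theorem \ref{thm:elem}, $f_0$ is a partial elementary map.

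Let $y$ be a countable tuple in a countable model $E$, and put $A=E\cap M_0$. Consider the many-sorted structure formed by the groups $M_\Lambda$, for $\Lambda$ proper, with their inclusions. It is saturated.

If two tuples $d,d'$ from these groups have the same type over $A$, then some automorphism of this structure fixes $A$ and carries $d$ to $d'$. By Lemma \ref{lem:local} it defines a local isomorphism of $M$ to itself. Together with the identity of $E$, it is elementary by Corollary \ref{cor:iso} and Theorem \ref{thm:elem}. So $d$ and $d'$ have the same type over $A\cup y$.

It follows that the type of $y$ over the countable set $A$ implies its type over $M_0$. Hence, by saturation, an elementary extension of $f_0$ to countably many further elements extends to any one more element. The same holds for its inverse. A back-and-forth construction of length $\omega_1$ gives the isomorphism.
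\end{proof}

\subsection{Proofs of Theorems A and B}\label{sec:end}

Now let $\Gamma$ be an arbitrary finite graph.

\begin{proof}[Proof of Theorem B]
We construct compatible isomorphisms $f_\Lambda\colon M_\Lambda\to M'_\Lambda$ fixing $\GG(\Lambda)$, by induction on the number of vertices of $\Lambda$.

If $\Lambda$ is a single vertex, both groups are saturated models of the theory of $(\BZ,+,1)$ of cardinality $\aleph_1$, so they are isomorphic.

If $\Lambda$ is a join, take the product of the isomorphisms of its directly indecomposable factors.

Otherwise, by Lemma \ref{lem:local}, the isomorphisms for the proper subgraphs of $\Lambda$ define a local isomorphism. Corollary \ref{cor:lift}, applied to $\Lambda$, extends it to $f_\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem A]
From a sentence $\phi$ with constants and predicates, one computes a sentence $\phi^*$ of arithmetic saying that $\phi$ holds in $\GG$. Suppose that $\PA_\Gamma$ proves neither $\phi^*$ nor $\neg\phi^*$. Then it has saturated models $\cN$ and $\cN'$ of cardinality $\aleph_1$ such that $\phi$ holds in $\GG(\cN)$ and fails in $\GG(\cN')$. This contradicts Theorem B.

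So an enumeration of the theorems of $\PA_\Gamma$ eventually produces $\phi^*$ or $\neg\phi^*$. The axioms of $\PA_\Gamma$ are true, so the answer obtained is correct.
\end{proof}

\end{document}
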